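\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\cO{{\mathcal O}}
\def\cR{{\mathcal R}}
\def\cG{{\mathcal G}}
\def\cE{{\mathcal E}}
\def\cW{{\mathcal W}}
\def\cP{{\mathcal P}}
\def\fM{{\mathfrak M}}
\def\fm{{\mathfrak m}}
\def\fc{{\mathfrak c}}
\def\fs{{\mathfrak s}}
\def\ve{\varepsilon}
\def\GL{{\rm GL}}
\def\GSp{{\rm GSp}}
\def\Sp{{\rm Sp}}
\def\Gal{{\rm Gal}}
\def\Fil{{\rm Fil}}
\def\Hom{{\rm Hom}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\cf}{{\it cf.\/}\ }

\begin{document}

\title[Modularity of semistable Calabi--Yau threefolds]{Modularity of semistable Calabi--Yau threefolds with $h^{2,1}=1$}
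\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

In this paper we prove that every semistable Calabi--Yau threefold $X$ over $\Q$ with $h^{2,1}=1$ is modular. By semistable we mean that the inertia group at each prime acts unipotently on the four-dimensional space $H^3(X_{\overline\Q},\Q_\ell)$. We show that the $L$-function of $H^3$ is either the $L$-function of a cuspidal automorphic representation of $\GL_4$ over $\Q$, or a product of the $L$-functions of two newforms of weights $4$ and $2$ (\cf theorem~\ref{CY}). In particular it is entire. Nothing is assumed about the residual representations, about ordinarity, or about the family in which $X$ lies. The result is a special case of a theorem on symplectic compatible systems of rank four with arbitrary regular weights (\cf theorem~\ref{main}).

Rigid Calabi--Yau threefolds over $\Q$ are modular as a consequence of Serre's conjecture (\cf\cite{KW}, \cite{GoY}). Consani and Scholten \cite{CS} studied a non-rigid quintic with $h^{2,1}=1$. They matched its traces of Frobenius with a Hilbert modular form over $\Q(\sqrt5)$, and they predicted a corresponding Siegel modular form of genus two and weight three. The Hilbert modularity was proved by Dieulefait, Pacetti and Sch\"utt \cite{DPS}, and the Siegel form is supplied by \cite{JLR}. This example and the later ones in \cite{CSS} and \cite{Du} are accessible because their cohomology is built from two-dimensional representations. In general one expects the image of Galois to be Zariski dense in $\GSp_4$. In that case there is numerical evidence \cite{GvS}, and a residual modularity result for one threefold \cite{DuT}. The general theorem available is potential automorphy \cite{BLGGT}, which gives only the meromorphic continuation of the $L$-function. What is missing is an analogue of Serre's conjecture for $\GSp_4$. The same difficulty appears for abelian surfaces (\cf\cite{BCGP}).

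Our proof follows the plan of Khare and Wintenberger: one removes the bad primes in turn, and one concludes with a discriminant bound in the manner of Tate. A bad prime $p$ is removed by moving the $p$-adic representation along an eigenvariety, as Newton and Thorne do for symmetric powers \cite{NT2}. The usual eigenvariety does not suffice here, since every refinement may be critical. We observe that one of the two maximal parabolic subgroups of $\GSp_4$ is always non-critical, and that a deformation in its direction lowers the rank of the monodromy.

One is left with a $2$-adic representation unramified outside $2$, and we show that its image is a pro-$2$ group. Under the generalized Riemann hypothesis this also follows from \cite{GhY}. The representation is thus residually trivial, and in general it is of large weight and not ordinary. We know of no published lifting theorem that covers this situation, so we prove one.

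Its local part is the potential diagonalizability of crystalline representations. The argument starts from Kisin's moduli of lattices \cite{Ki09}. Convolution resolutions of these moduli are also used by Bartlett, Le Hung and Levin \cite{BLL}, who treat dimension three in minimal weight. In the global part, Selmer groups are killed only up to bounded torsion. This idea comes from the work of Pan \cite{Pan} and of Newton and Thorne \cite{NT1}. Approximation modulo high powers of $p$ is used in \cite{FKP}, \cite{Th} and \cite{DT}. The last two papers contain recent results in dimension two on the residually reducible case, whose study began with \cite{SW}.

There are two problems that we leave open. We do not treat inertia groups with a non-trivial finite part at an odd prime, as occurs at $5$ for the quintic of \cite{CS}. Nor do we prove Serre's conjecture for $\GSp_4$ itself.

The paper is arranged as follows. Paragraph~\ref{s1} collects the results that we quote. Paragraphs~\ref{s2} and \ref{s3} contain the local and the global part of the lifting theorem, and paragraph~\ref{s4} the discriminant bound. In paragraph~\ref{s5} we lower the monodromy at a bad prime. The main theorems are proved in paragraph~\ref{s6}.

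\section{Compatible systems of rank four.}\label{s1}

In this paragraph we fix the notation and we recall some known facts.

We write $\ve$ for the cyclotomic character, with Hodge--Tate weight $-1$. Frobenius elements are geometric. The coefficient field $E/\Q_p$, with integers $\cO$ and uniformizer $\varpi$, is enlarged whenever necessary. A Galois representation is {\it strongly irreducible} if it is absolutely irreducible on every open subgroup. It is {\it automorphic} if it is attached to a regular algebraic cuspidal representation of a general linear group.

\smallskip
(A) A totally real field has a solvable totally real extension with prescribed Galois completions at finitely many finite places, linearly disjoint from a given finite extension \cite[Lemma 4.1.2]{CHT}. For a polarized representation that remains irreducible, automorphy ascends and descends along solvable extensions of totally real or CM fields \cite[Lemma 2.2.2]{BLGGT}.

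(B) Let $F$ be a CM field, unramified over its real subfield $F^+$ at all finite places and split at those above $p$. There is a definite unitary group $G$ over $F^+$ in four variables, quasi-split at the finite places. Its automorphic representations have semisimple Galois representations $\rho$ with $\rho^c\simeq\rho^\vee\ve^{-3}$. Up to semisimplification, they are compatible with the local correspondence at the split places. They are crystalline when the level is prime to $p$. An irreducible conjugate self-dual $\rho$, ramified only at split places, arises in this way if and only if it is automorphic \cite{La}. In that case its Weil--Deligne representations are pure, and are given by the local correspondence at all finite places \cite{Ca}.

Given a finite set of primes $\Sigma$, we put $F_\Sigma=\Q(\sqrt{-r},\sqrt{-r'})$. Here $r\ne r'$ are primes congruent to $3$ modulo $4$, chosen so that $\Sigma$ splits completely in $F_\Sigma$. If $p\in\Sigma$, the compositum of $F_\Sigma$ with a totally real field is a field as in (B).

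(C) Call $\rho$ {\it large} if $\rho(G_{F(\zeta_{p^\infty})})$ is absolutely irreducible and its regular semisimple elements are dense in it. These elements then span $M_4(E)$, so the group is enormous in the sense of \cite{NT1}. By \cite[Theorem A]{NT1}, a large automorphic $\rho$ as in (B) satisfies $H^1_f(F^+,\ad\rho)=0$.

A strongly irreducible representation into $\GSp_4$ with multiplier $\ve^{-3}$ has Zariski closure $\GSp_4$ or ${\rm Sym}^3\GL_2$. Indeed these are the only possible identity components, and each is its own normalizer. Hence such a representation is large over every $F$.

(D) An irreducible, odd, finitely ramified representation $G_\Q\to\GL_2(\overline\Q_\ell)$ which is de Rham with distinct weights is a Tate twist of the representation of a newform. This case of the Fontaine--Mazur conjecture is the work of Kisin, Emerton and many others. It was completed in \cite{Pan} for $\ell\ge5$, and in the preprints \cite{Zh} for $\ell=3$ and \cite{OAI} for $\ell=2$. We use it only in the next lemma.

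\smallskip
By a compatible system we mean a weakly compatible system of semisimple representations of $G_\Q$, in the sense of \cite[\S5.1]{BLGGT}.

\begin{lem}\label{red}
Let $\cR$ be a compatible system of rank four, pure of weight $3$, with Hodge--Tate weights $k_1<k_2<k_3<k_4$ and $\cR^\vee\simeq\cR\otimes\ve^3$. If one member of $\cR$ is reducible, then $\cR$ is a sum of Tate twists of the systems of two newforms.
\end{lem}
\begin{proof}
One has $k_i+k_{5-i}=3$. By purity, the determinant of a constituent $\tau$ of dimension $d$ has Hodge--Tate weight $3d/2$. So a proper constituent has dimension $2$, and its weights are $\{k_1,k_4\}$ or $\{k_2,k_3\}$. The constituent $\tau^\vee\ve^{-3}$ has the same weights, hence it is isomorphic to $\tau$. Complex conjugation therefore has trace zero on $\tau$, and (D) applies.
\end{proof}

\begin{defn}
A system as in lemma~\ref{red} is {\it admissible} if its members are symplectic with multiplier $\ve^{-3}$, and one of them is strongly irreducible.
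\end{defn}

The weight $3$ is a normalization: any odd weight is reduced to it by a Tate twist.

\begin{prop}\label{adm}
Let $\cR$ be an admissible system.
\begin{enumerate}
\item All its members are strongly irreducible.
\item For any finite set of primes $\Sigma$, it becomes automorphic over a totally real Galois field in which $\Sigma$ splits completely.
\item Its Frobenius semisimple Weil--Deligne representation at a prime $p$ is pure, and is the same for all members, the $p$-adic ones included.
\end{enumerate}
Conversely, let $\rho:G_\Q\to\GSp_4(\overline\Q_p)$ be strongly irreducible, with multiplier $\ve^{-3}$, and automorphic over a totally real Galois field. Then $\rho$ belongs to an admissible system.
\end{prop}
\begin{proof}
All members are irreducible by lemma~\ref{red}. One of them has connected Zariski closure by (C), hence all have \cite[Lemma 5.3.1]{BLGGT}. This proves (1).

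For (2) we use a device of Snowden \cite{Sn}. Choose an $\ell$-adic member $\rho$, with $\ell$ large, which is Fontaine--Laffaille and whose reduction $\bar\rho$ is irreducible over $\Q(\zeta_\ell)$ \cite[Proposition 5.3.2]{BLGGT}. The proof of \cite[Theorem 3.1.2]{BLGGT} constructs a real abelian field $L$, a finite extension $L'/L$, and a smooth geometrically connected variety $T/L$ with points at all real places. They have the following property. Suppose that a totally real extension of $L$ is linearly disjoint from $L'$, and that $T$ has a point over it satisfying certain non-empty open conditions above two auxiliary primes. Then $\bar\rho$ is ordinarily automorphic over this field, and so $\rho$ is automorphic over it \cite[Theorem 4.2.1]{BLGGT}.

By (A) there is a totally real $L_1\supset L$, solvable over $\Q$ and disjoint from $L'$, over whose completions above $\Sigma$ and the auxiliary primes $T$ has points of the required kind. Apply the theorem of Moret-Bailly \cite[Proposition 3.1.1]{BLGGT} to ${\rm Res}_{L_1/\Q}T$. It gives a totally real Galois field $F^+$, split at $\Sigma$ and disjoint from $L_1L'$, with a suitable point in $T(F^+L_1)$. Now descend from $F^+L_1$ to $F^+$ by (A).

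Statement (3) follows from (2) and \cite{Ca}, on taking $p\in\Sigma$. The converse is the argument with Brauer's theorem in \cite[Theorem 5.5.1]{BLGGT}, which uses only irreducibility and potential automorphy. The other members are irreducible by lemma~\ref{red}. They are strongly irreducible as in (1), and symplectic by the sign statement of \cite[Theorem 2.1.1]{BLGGT}.
\end{proof}

\section{Crystalline representations and sums of characters.}\label{s2}

In this paragraph $K$ is a finite extension of $\Q_p$, with residue field $k$ and maximal unramified subfield $K_0$.

Two crystalline representations $G_K\to\GL_n(E)$ are {\it linked} if, over a finite extension of $K$, they lie on one irreducible component of the generic fiber of a crystalline lifting ring of the trivial representation. This generic fiber is smooth \cite{Ki08}, so we have an equivalence relation. Two members of a crystalline family over a connected reduced affinoid are linked, because an open subgroup acts trivially modulo $p$ on the whole family. Conjugating by a connected affinoid in $\GL_n$, one sees that the choice of bases does not matter.

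\begin{thm}\label{PD}
Over a finite extension of $K$, every crystalline representation $r$ is linked to a direct sum of crystalline characters.
\end{thm}

We may assume that $r$ is trivial modulo $\varpi$. We may also assume that its weights $\lambda_\tau=(\lambda_{\tau,1}\ge\dots\ge\lambda_{\tau,n})$, for $\tau:K\to E$, lie in $[0,h]$. Fix a uniformizer $\pi$ with Eisenstein polynomial $P(u)$, and put $K_\infty=K(\pi^{1/p^\infty})$.

A Kisin module is a $\varphi$-stable $W(k)[[u]]$-lattice $\fM$ in the covariant \'etale $\varphi$-module of a representation of $G_{K_\infty}$, such that $P^h$ kills $\fM/\varphi^*\fM$. It has {\it type} $\lambda$ if
\[
(\fM/\varphi^*\fM)[1/p]\simeq\bigoplus_{\tau,i}E[u]/(u-\tau\pi)^{\lambda_{\tau,i}}.
\]
The representation $r$ has a unique Kisin module, and it has type $\lambda$ \cite{Ki06}. The lifts of height $\le h$ of the trivial representation of $G_{K_\infty}$ are classified by a noetherian complete local ring $R$ \cite{Kim}.

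\begin{lem}\label{kisin}
After a finite extension of $K$, there is a sum $r'$ of crystalline characters of weights $\lambda$, and an irreducible closed $Z\subset\Spec R[1/p]$ containing $r$ and $r'$, in which the points of type $\lambda$ form an open set.
\end{lem}
\begin{proof}
Order the pairs $(\tau,j)$, $1\le j\le h$. Let $\mathcal L$ classify a Kisin module for the universal lift, together with a chain of submodules from $\fM$ down to $\varphi^*\fM$. The quotient at step $(\tau,j)$ is required to be locally free of rank $\#\{i:\lambda_{\tau,i}\ge j\}$ over the base, with $W(k)[[u]]$ acting through $\tau$ and $u\mapsto\tau\pi$. By \cite[\S1]{Ki08}, $\mathcal L$ is projective over $R$.

Its completed local rings at closed points are formally smooth over $\cO$. In fact one can lift in turn the free module $\fM$, each step of the chain (a point of a Grassmannian), the isomorphism of the Frobenius twist of $\fM$ with the last step, and the basis of the Galois representation. So the connected components of $\mathcal L$ are irreducible. The type is at most $\lambda$ on $\mathcal L[1/p]$, and equality is an open condition. A Kisin module of type $\lambda$ over $\cO$ has a chain, by properness. It is therefore enough to join the points given by $r$ and by some $r'$ inside the closed fiber of $\mathcal L\to\Spec R$.

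For an embedding $\kappa$ of $k$, put $\mu_\kappa=\sum_{\tau|\kappa}\lambda_\tau$. Let $\mathcal K$ be the variety of lattices $\overline\fM$ in the trivial $\varphi$-module $(k\otimes\overline\F_p)((u))^n$ for which $\varphi^*\overline\fM$ has relative position $\le(\mu_\kappa)$. The closed fiber of $\mathcal L$ maps properly onto $\mathcal K$. The fibers of this map are Spaltenstein varieties, which are connected \cite{Spa}. Hence it is enough to join the two points in $\mathcal K$.

The diagonal torus of $\GL_n$ acts on $\mathcal K$. The closure of the orbit of the lattice of $r$ is projective and connected, so it contains a fixed point. This is a sum of lattices of rank one, on which $\varphi$ is given by $u^{\nu_{\kappa,i}}$. The vector $\nu_\kappa$ is in the convex hull of the permutations of $\mu_\kappa$. So for some $d\ge1$ there are permutations $w_{\kappa,l}$ with
\[
d\nu_\kappa=\sum_{l=1}^dw_{\kappa,l}\,\mu_\kappa.
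\]
Replace $K$ by $K(\pi^{1/d})$. On Kisin modules, and on the orbit closure, this is the substitution $u\mapsto u^d$. Choose a crystalline character $\chi_i$ with weight $(w_{\kappa,l}\lambda_\tau)_i$ at the $l$-th embedding above $\tau$. After an unramified twist, its Kisin module reduces to the $i$-th summand of the fixed lattice. Then $r'=\bigoplus\chi_i$ is as required.
\end{proof}

The points of $Z$ are only representations of $G_{K_\infty}$. We now turn them into crystalline representations by a small change of the de Rham lattice.

\begin{proof}[Proof of theorem~\ref{PD}]
Over $Z$ there is a family of Kisin modules \cite[Corollary 1.7]{Ki08}. Put $D=\fM/u\fM$. Near $u=\pi$ one identifies $\varphi^*\fM$ with $D\otimes_{K_0}K[[u-\pi]]$ \cite[Lemma 2.2]{Ki08}. Over the semilocal ring of $Z$ at $r$ and $r'$ the module $D$ is free, and the type is $\lambda$. So
\[
\fM=g(u-\pi)\,(u-\pi)^{-\lambda}\,\varphi^*\fM
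\]
near $u=\pi$, where $g$ is a matrix polynomial of degree $<h$ with invertible constant term. At $r$ and $r'$ this lattice is defined by the Hodge filtration \cite[\S1.2]{Ki06}. The stabilizer of $(u-\pi)^{-\lambda}$ is an extension of general linear groups by a split unipotent group. We may therefore modify $g$ so that it specializes to a {\it constant} polynomial at both points.

These data extend to the complement of a hypersurface of $Z$. The associated rigid space is irreducible. Choose in it a connected reduced affinoid containing $r$ and $r'$, with ring $A$, and let $V$ be the universal representation over $A$.

From now on all period rings are completely tensored with $A$. By \cite[\S2.4]{Ki08}, applied to $V$ and to a twist of its dual, there is a $\varphi$-equivariant isomorphism
\[
D\otimes B^+_{cris}[1/t]\simeq V\otimes B^+_{cris}[1/t].
\]
At $r$ and $r'$ it is the crystalline comparison. We let $G_K$ act on the left side through the second factor. Put $L_0=D\otimes B^+_{dR}$, $L_1=t^{-h}L_0$ and $L=V\otimes B^+_{dR}$. Then $L_0\subset L\subset L_1$, and
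\[
L=g_0\,t^{-\lambda}L_0,\qquad g_0=g([\pi^\flat]-\pi).
\]
Let $\mathcal V$ be the module of $\varphi$-invariants that lie in $L_1$. It is stable under $G_K$. With $B_e=B_{cris}^{\varphi=1}$, the fundamental exact sequence
\[
0\to\Q_p\to\Fil^{-h}B_e\to t^{-h}B_{dR}^+/B_{dR}^+\to0
\]
splits as a sequence of $\Q_p$-Banach spaces. It gives a split sequence of Banach $A$-modules
\[
0\to V\to\mathcal V\xrightarrow{\ q\ }L_1/L\to0 .
\]

By a theorem of Colmez \cite{Co}, $\overline K$ is dense in $B_{dR}^+/t^h$. Choose $\eta\in\overline K$ close to $[\pi^\flat]-\pi$. Put $K'=K(\eta)$, $g'=g(\eta)$ and $L'=g't^{-\lambda}L_0$. Then $L'$ and $V'=\mathcal V\cap L'$ are stable under $G_{K'}$.

The module $V'$ is the kernel of the map
\[
\mathcal V\to L_1/L_0\xrightarrow{\ g_0g'^{-1}\ }L_1/L_0\to L_1/L,
\]
which is a small perturbation of the split surjection $q$. So $V'$ is free of rank $n$, and its formation commutes with specialization. It has a basis whose matrix $Y$, relative to a basis of $V$, has entries in $\Fil^{-h}B_e$ and is close to $1$. Since $\det L'=\det L$, the element $\det Y$ lies in $B_e\cap B_{dR}^+=A$. It is close to $1$, hence a unit. Therefore
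\[
V'\otimes B_{cris}^+[1/t]=D\otimes B_{cris}^+[1/t],\qquad V'\otimes B_{dR}^+=L'.
\]

If $Y'$ is the matrix of this basis relative to a basis of $D$, then $\sigma\in G_{K'}$ acts by $Y'^{-1}\sigma(Y')\in\GL_n(A)$. This is continuous in $\sigma$. Thus $V'$ is a family of crystalline representations of $G_{K'}$, of weights $\lambda$. At the two marked points $g'=g_0$, so $V'$ specializes there to $r$ and $r'$.
\end{proof}

\section{A lifting theorem at the prime 2.}\label{s3}

This paragraph is devoted to the proof of the following statement.

\begin{thm}\label{lift}
Let $\rho_1:G_\Q\to\GSp_4(\overline\Q_2)$ be strongly irreducible, with multiplier $\ve^{-3}$ and pro-$2$ image. Assume that it is unramified outside $2$, and potentially crystalline with weights $k_1<\dots<k_4$. Then $\rho_1$ is automorphic.
\end{thm}

We join $\rho_1$ to an induced representation $\rho_0$ by a family, defined at first only modulo a fixed power of $2$. With the help of auxiliary primes we refine it to a crystalline family of arbitrarily high precision. Finally we carry an eigenvector along it.

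Throughout, $F=F^+F_{\{2\}}$, where $F^+$ is reached by a tower of solvable totally real extensions. By (A) it suffices to prove automorphy over such a field. At a split place of $F^+$ we fix one place of $F$ above it, and write $G_v$ for the decomposition group. We put $\Gamma_0=G_{F(\zeta_{2^\infty})}$.

Let $\cG=(\GL_4\times\GL_1)\rtimes\{1,\jmath\}$ be the group of \cite{CHT}, in which $\jmath(g,\mu)\jmath^{-1}=(\mu\,{}^tg^{-1},\mu)$. All homomorphisms $G_{F^+}\to\cG$ will have multiplier $\ve^{-3}$. Fix a complex conjugation $c$. Such a homomorphism amounts to a representation $\rho$ of $G_F$ with a perfect symmetric form $B$ satisfying $B(\rho(\sigma)x,\rho(\sigma^c)y)=\ve^{-3}(\sigma)B(x,y)$. An element $(A,1)\jmath$ is an involution exactly when $A$ is symmetric.

\begin{lem}\label{start}
For a suitable $F$, there are $r_0,r_1:G_{F^+}\to\cG(\cO)$ with the following properties.
\begin{enumerate}
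\item They are unramified outside $2$, congruent modulo $\varpi$, and residually trivial on $G_F$.
\item On $G_F$, $r_1$ gives $\rho_1$, and $r_0$ gives a large automorphic representation $\rho_0$.
\item At each $v|2$ they lie on one component of a crystalline lifting ring.
\end{enumerate}
\end{lem}
\begin{proof}
By theorem~\ref{PD} we may assume that each $\rho_1|_{G_v}$, $v|2$, is linked to a sum of residually trivial crystalline characters $\chi_{v,i}$. Choose a totally real cyclic quartic extension $M^+/F^+$, split above $2$ and totally ramified at some odd place. Put $M=M^+F$.

By \cite[Lemma A.2.5]{BLGGT} there is a character $\theta$ of $G_M$, with $\theta\theta^c=\ve^{-3}$, which agrees on inertia with the $\chi_{v,i}$ at the four places above $v$. We remove its part of odd order. Let $\theta_1,\dots,\theta_4$ be its conjugates, in cyclic order. We number the $\chi_{v,i}$ so that $\theta_1$ and $\theta_3$ receive the two smallest weights at some embedding.

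The representation $\rho_0={\rm Ind}\,\theta$ is automorphic by cyclic induction, and it is linked to $\rho_1$ at each $v|2$. The characters $\theta_i/\theta_j$, $i\ne j$, and $\theta_1\theta_3/\theta_2\theta_4$ are anticyclotomic of infinite order. So they have infinite image on $\Gamma_0\cap G_M$. Moreover $\Gamma_0$ maps onto $\Gal(M/F)$. According to the order of $\sigma$ in that group, the characteristic polynomial of $\rho_0(\sigma)$ is
\[
\textstyle\prod(X-\theta_i(\sigma)),\qquad (X^2-\theta_1(\sigma^2))(X^2-\theta_2(\sigma^2))\qquad\text{or}\qquad X^4-\theta_1(\sigma^4).
\]
It follows that $\rho_0$ is large.

Both $\rho_i$ carry symmetric forms $B$. For $\rho_1$ one takes $\langle x,\rho_1(c)y\rangle$, and for $\rho_0$ one uses \cite[Theorem 2.1.1]{BLGGT}. The images are pro-$2$. So, after enlarging $E$, each $\rho_i$ has a lattice $\bigoplus\cO e_i$ with trivial reduction. Its dual lattice also has trivial reduction, and we may write it as $\bigoplus\varpi^{a_i}\cO e_i$. The lattice spanned by the $\varpi^{a_i/2}e_i$ is then self-dual, with trivial reduction.

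If the reduction of $B$ is not alternating, take an orthonormal basis. Replace $e_1,e_2$ by $s^{-1}(e_1+\sqrt{-1}e_2)$ and $se_1$, where $s$ has small positive valuation, and do the same with $e_3,e_4$. The reduction of the representation stays trivial, and that of $B$ becomes alternating. All perfect alternating forms are equivalent, so we obtain $r_0\equiv r_1$.

A last extension of $F^+$ makes $r_0$ unramified outside $2$ and achieves (3). The image of $(r_0,r_1)$ is a finitely generated pro-$2$ group. It does not change if the extension is disjoint from the finite one cut out by its Frattini quotient.
\end{proof}

Let $\Gamma$ be the image of $(r_0,r_1)$. All later extensions of $F^+$ will preserve it.

For $v|2$, choose a connected affinoid open containing $r_0|_{G_v}$ and $r_1|_{G_v}$ in the generic fiber of the lifting ring. Take the product of these affinoids and of the disc $|y|\le|\varpi|$. It is smooth and connected. It has two marked points $x_0$ and $x_1$, at which $y=0$ and $y=\varpi$.

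Let $z$ run through $y$ and generators of the maximal ideals of the lifting rings. For $e$ large, the functions $z$ and $z^e/\varpi$ are topologically nilpotent. Let $\Lambda$ be the closed $\cO$-algebra that they generate. It is a complete noetherian local {\it domain}, with maximal ideal $\fm$ and two points $x_0,x_1:\Lambda\to\cO$. It carries representations $\delta_v:G_v\to\GL_4(\Lambda)$ which specialize to $r_0$ and $r_1$. The lifting rings and $\cO[[y]]$ have finite image in $\Lambda/2^b$, for every $b$. We put
\[
J=\ker x_0\cap\ker x_1,\qquad I_a=2^aJ=J\cap2^a\Lambda .
\]

Let $\cP\subset\cG(\cO[[y]])$ be the group of elements with constant multiplier whose pair of specializations lies in $\Gamma$. By linear interpolation $\cP\to\Gamma$ is onto. Since symmetry is a linear condition, every complex conjugation lifts to an involution of $\cP$.

The matrices in $\cP$ with multiplier $1$ include all those congruent to $1$ modulo $y(y-\varpi)$. They also act absolutely irreducibly at both points. So their span contains $2^{c_1}M_4(\cO[[y]])$ for some $c_1$. Let $c_2$ be the least valuation of $\ve(\sigma)-1$ for $\sigma\in G_F$. Put
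\[
e_0=4c_1+c_2,\qquad m=2e_0+1,\qquad b=6e_0+1 .
\]
These constants depend only on $\Gamma$.

\begin{lem}\label{approx}
After an extension of $F^+$, there is a homomorphism $\gamma:G_{F^+}\to\cG(\Lambda/I_b)$, unramified outside $2$, which specializes to $r_0$ and $r_1$. Its image is the image of $\cP$, and it agrees with $\delta_v$ on $G_v$ for $v|2$.
\end{lem}

At a place of the larger field, $\delta_v$ means the restriction of the old one. If the decomposition group has been conjugated, we conjugate $\delta_v$ by a corresponding element of $\cP$.

\begin{proof}
The image of $\cP$ modulo $I_b$ is a pro-$2$ group, and it maps onto $\Gamma$ with finite kernel. So it is reached from $\Gamma$ by central extensions by $\Z/2$. We lift $(r_0,r_1)$ through one of them at a time. We keep the lift surjective, and we keep each complex conjugation in the image of an involution of $\cP$.

At each step the obstruction lies in ${\rm Br}(F^+)[2]$, and it vanishes at the real places. So it is killed by a totally real quadratic extension. We choose this extension ramified at a new prime, so that the image does not change. Then we twist the lift by a quadratic character. Its signs are chosen to give the right values on complex conjugations. It is taken ramified at a further new prime, which makes the lift surjective.

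Finally, by (A), we make the lift unramified outside $2$, and we make it and $\delta_v$ trivial modulo $2^b$ on each $G_v$, $v|2$. They then agree modulo $J$ and modulo $2^b$, hence modulo $I_b$.
\end{proof}

The field $F$ is now fixed. Let $L$ be the finite extension of $F(\zeta_{2^m})$ cut out by $\gamma$ modulo $2^m$. Let $L'$ be its maximal abelian extension of exponent $2^m$ unramified outside $2$. Choose $\sigma_1,\dots,\sigma_q\in\Gamma_0$ representing all the elements of the image of $\Gamma_0$ in $\Gal(L'/F)$. As $\rho_0$ and $\rho_1$ are large, we may take each $\sigma_j$ regular semisimple under both.

For $N$ large, choose a set $Q_N=\{v_1,\dots,v_q\}$ of split places with the following property. The Frobenius $\phi_j$ at $v_j$ agrees with $\sigma_j$ in $\Gal(L'/F)$, and under $\rho_0$, $\rho_1$ and $\ve$ modulo $2^N$. In particular the norm $q_j$ of $v_j$ is $1$ modulo $2^N$. Let $\tau_j$ generate the tame inertia group at $v_j$. Let $G_N$ be the Galois group over $F^+$ with ramification allowed at $2$, $\infty$ and $Q_N$.

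For a finitely generated $\Lambda/2^m$-module $W$, put $M=\ad\gamma\otimes W$. Let $L_j\subset H^1(G_{v_j},M)$ consist of the classes whose value on $\tau_j$ lies in $\sum_i\gamma(\phi_j)^i\otimes W$.

\begin{lem}\label{dual}
The number $2^{e_0}$ kills the locally trivial classes in $H^2(G_N,M)$. It also kills the cokernel of
\[
H^1(G_N,M)\to\bigoplus_{v|2}H^1(G_v,M)\oplus\bigoplus_jH^1(G_{v_j},M)/L_j .
\]
\end{lem}
\begin{proof}
By passage to the limit we may take $W$ finite. By Poitou--Tate duality, it is enough to kill the classes $\psi\in H^1(G_N,\ad\gamma\otimes W^\vee(1))$ that are orthogonal to all the $L_j$. Such a class is unramified at $Q_N$, so it factors through $L'$. It satisfies $\tr(\psi(\phi_j)\gamma(\phi_j))=0$. By the choice of the $\sigma_j$, this identity holds on the whole of $\Gamma_0$.

Thus $\partial(\sigma)=\psi(\sigma)\gamma(\sigma)$ extends to a derivation of $\Lambda[\Gamma_0]$ with trace zero. The image $\mathcal A$ of $\Lambda[\Gamma_0]$ in $M_4(\Lambda/2^m)$ contains $e_{ij}=2^{c_1}E_{ij}$, where $E_{ij}$ are the matrix units. If $\gamma(z)=0$, then $\tr(\partial(z)\gamma(z'))=\tr\partial(zz')=0$ for all $z'$. So $\partial'=2^{c_1}\partial$ is a derivation of $\mathcal A$.

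Put $X=\sum_i\partial'(e_{i1})e_{1i}$. Expanding $\sum_i\partial'(ae_{i1})e_{1i}$ once by the Leibniz rule and once by linearity, one finds
\[
2^{2c_1}\partial'(a)=Xa-aX .
\]
Hence $2^{3c_1}\psi$ is inflated from the abelian group $\Gal(F(\zeta_{2^\infty})/F^+)$, with values in the $\Gamma_0$-invariants. These invariants become scalar after multiplication by $2^{c_1}$. An element $\sigma\in G_F$ acts on the scalars by $\ve(\sigma)$, and it acts trivially on the cohomology of an abelian group. So $2^{c_1+c_2}$ kills the inflated class.
\end{proof}

Call $r:G_N\to\cG(\Lambda/I_a)$ {\it good} if it satisfies three conditions.
\begin{itemize}
\item It is congruent to $\gamma$ modulo $I_{b-2e_0}$.
\item For $v|2$, its restriction to $G_v$ is conjugate to $\delta_v$ by a matrix congruent to $1$ modulo $I_{b-2e_0}$.
\item For each $j$, one has $r(\tau_j)=1+\sum_{i=0}^3y_{j,i}\,r(\phi_j)^i$ with $y_{j,i}\in I_{b-2e_0}$.
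\end{itemize}

\begin{prop}\label{newton}
There is a good homomorphism modulo $I_{N-m}$.
\end{prop}
\begin{proof}
The homomorphism $\gamma$ is good modulo $I_b$. Suppose that $r$ is good modulo $I_a$, with $b\le a<N-m$. We identify each $I_s/I_{s+m}$ with $W=J/2^mJ$. The natural map $I_s/I_{s+m}\to I_{s-e_0}/I_{s+m-e_0}$ is then multiplication by $2^{e_0}$.

Locally, $r$ has good lifts modulo $I_{a+m}$. At a real place one lifts a symmetric matrix. Above $2$ one uses $\delta_v$. At $v_j$ one lifts $r(\phi_j)$ and the $y_{j,i}$, and the tame relation holds since $q_j\equiv1$ modulo $2^N$. So the obstruction to a global lift is locally trivial, and $2^{e_0}$ kills it. This means that $r$ modulo $I_{a-e_0}$ has a lift $r'$ modulo $I_{a+m-e_0}$.

Above $2$ and at $Q_N$, the lift $r'$ differs from the good local lifts by cocycles with values in $\ad\gamma\otimes I_{a-e_0}/I_{a+m-e_0}$. Map them to $\ad\gamma\otimes I_{a-2e_0}/I_{a+1}$. By lemma~\ref{dual} they now come from one global cocycle, up to coboundaries and elements of the $L_j$. We correct $r'$ modulo $I_{a+1}$ by this cocycle.

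A coboundary changes a local lift by conjugation. An element of $L_j$ preserves the shape of $r(\tau_j)$, because $I_{b-2e_0}I_{a-2e_0}\subset I_{a+1}$. So the result is good modulo $I_{a+1}$.
\end{proof}

We pass to the automorphic side. Fix a split place $w$ outside $2$ and the $Q_N$, and a level at $w$ so small that all arithmetic stabilizers are trivial. Consider the $\cO$-valued forms on $G$ of the weight of $\rho_0$, with hyperspecial level outside $w$ and $Q_N$. At $v_j$ the level is the kernel of the map from the Iwahori subgroup to the $2$-part $\Delta_j$ of its finite torus. Let $H_N$ be the localization of this space at the trivial residual representation.

The module $H_N$ is free over $\cO[\prod\Delta_j]$, and its coinvariants $H_N^0$ are the forms of Iwahori level at $Q_N$. We regard $H_N$ as a module over $S=\cO[[t_{j,i}-1]]$, where $t_{j,1},\dots,t_{j,4}$ are the diamond operators attached to $\tau_j$.

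Let $R_N$ be the universal complete local $S$-algebra with the following data. The first is a determinant \cite{Ch} of $G_F$, with trace $T$, which lifts the trivial one and is unramified outside $2$, $w$ and $Q_N$. The second is a set of elements $u_{j,i}\equiv1$. They are subject to three conditions.
\begin{enumerate}
\item[(a)] $T(\sigma^c)=\ve^{-3}(\sigma)T(\sigma^{-1})$.
\item[(b)] $T(\phi_j^a\tau_j^{a'})=\sum_iu_{j,i}^at_{j,i}^{a'}$ for all $a,a'\in\Z$.
\item[(c)] For each finite quotient $A$ and each $v|2$, the quotient of $A[G_F]$ by the kernel of the form $T(zz')$ is a torsion crystalline $G_v$-module.
\end{enumerate}
Here torsion crystalline means a subquotient of a lattice in a crystalline representation with weights in $[k_1,k_4]$. Condition (c) is a variant of the one of Wake and Wang-Erickson used in \cite{NT1}. It is stable under subrings, quotients and products, so it defines a quotient ring.

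The determinant factors through a pro-$2$ group whose number of generators is bounded independently of $N$. So $R_N$ has a bounded number of generators as well \cite[\S3]{Ch}. By (B), $R_N$ acts on $H_N$, with the $u_{j,i}$ acting as Bernstein's operators. Relation (b) holds because its right side lies in the Bernstein center.

The representation $\rho_0$ gives a point $z_N:R_N\to\cO$. At this point $t_{j,i}=1$, and the $u_{j,i}$ are the eigenvalues of $\rho_0(\phi_j)$, in any chosen order. The corresponding oldform is an eigenvector in $H_N^0$, which we may take not divisible by $\varpi$.

\begin{lem}\label{unram}
The length of $\Omega_{R_N/S}\otimes_{z_N}\cO$ is bounded independently of $N$.
\end{lem}
\begin{proof}
We must bound the order of an $S$-derivation $\partial:R_N\to E/\cO$. In what follows we allow ourselves to multiply by bounded powers of $2$.

By the comparison of pseudocharacters with representations \cite[\S2.2]{NT1}, one has $\partial T=\tr(\psi\rho_0)$ for a cocycle $\psi$ with values in $\ad\rho_0\otimes E/\cO$. The constant in this comparison depends only on the image of $\rho_0$.

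By (b), $\tr(\rho_0(\phi_j)^a\psi(\tau_j))=0$ for all $a$. Also $\phi_j$ acts on $\psi(\tau_j)$ by $q_j^{-1}$. The eigenvalues of $\rho_0(\phi_j)$ converge to distinct limits, so these two facts force $\psi(\tau_j)=0$. By (a) the same holds at the conjugate place. Hence $\psi$ is unramified outside $2$ and $w$.

The algebra spanned by the deformation $(1+\psi)\rho_0$ contains a bounded multiple of the full matrix algebra. So the kernel of its trace form has bounded exponent. By (c), $\psi$ therefore defines torsion crystalline extensions above $2$.

The classes with these two properties whose trace satisfies (a) form a cofinitely generated group, which does not depend on $N$. By Liu's theorem \cite{Liu}, its rational Tate module consists of crystalline conjugate self-dual classes. They are unramified at $w$ by purity. So they lie in $H^1_f(F^+,\ad\rho_0)$, which vanishes by (C). The group is thus finite, and $\partial T$ has bounded order.

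The Newton identities then bound $\partial$ on the other coefficients of the determinant. Relation (b) bounds it on the $u_{j,i}$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{lift}]
Suppose that $\rho_1|_{G_F}$ is not automorphic. There are finitely many eigensystems of the given weight and level at $w$ that are unramified elsewhere. So there is a polynomial $t$, in finitely many of the values $T(\sigma)$, which vanishes on all of them but not at $\rho_1$. An irreducible representation with an Iwahori-fixed vector which is not spherical has two parameters with ratio $q_j$. Therefore
\[
f_N=t\prod_j\prod_{i\ne i'}(u_{j,i}-q_ju_{j,i'})\in R_N
\]
annihilates $H_N^0$.

Let $r_N$ be given by proposition~\ref{newton}. The ring $\Lambda$ is compact. So along a subsequence the $y_{j,i}$, and the characteristic polynomials of the $r_N(\phi_j)$, converge. Replace $\Lambda$ by the domain obtained by adjoining the roots $u_{j,i}$ of the limit polynomials. Extend $x_0$ and $x_1$ to it, enlarging their ring of values. We make $\Lambda$ an $S$-algebra by
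\[
t_{j,i}\mapsto1+\sum_ly_{j,l}\,u_{j,i}^l .
\]
The ideal $\fs\subset\Lambda$ generated by the $t_{j,i}-1$ vanishes at $x_0$ and $x_1$.

There are quotients $\Lambda_N=\Lambda/\fm^{n_N}$, with $n_N\to\infty$, for which $r_N$ defines an $S$-algebra map $\xi_N:R_N\to\Lambda_N$ and $\overline H_N=H_N\otimes_S\Lambda_N$ is free over $\Lambda_N$. Condition (c) holds because $\delta_v$ comes from a crystalline lifting ring. Moreover $x_0\circ\xi_N\equiv z_N$ modulo powers of $\varpi$ that tend to infinity.

Let $\mathfrak a_N$ be the kernel of $\xi_N:R_N\otimes_S\Lambda_N\to\Lambda_N$. Its Fitting ideal annihilates it. This ideal maps onto the Fitting ideal of $\mathfrak a_N/\mathfrak a_N^2=\Omega_{R_N/S}\otimes\Lambda_N$. By lemma~\ref{unram} there is therefore an element $j_N$, with $j_N\mathfrak a_N=0$, such that $x_0\xi_N(j_N)$ has bounded valuation.

Let $\fc_N\subset\Lambda_N$ be the ideal generated by the matrix entries of $j_N$ on $\overline H_N$. Specialize at $x_0$ and apply $j_N$ to the oldform. One sees that $x_0(\fc_N)$ contains an element of bounded valuation.

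The ring $R_N$ acts on $j_N\overline H_N$ through $\xi_N$. Since $f_N\overline H_N\subset\fs\overline H_N$, we get
\[
\xi_N(f_N)\,j_N\overline H_N=j_Nf_N\overline H_N\subset\fs\,j_N\overline H_N .
\]
Hence $\xi_N(f_N)\,\fc_N\subset\fs\,\fc_N$.

Along a further subsequence, $\xi_N(f_N)$ converges to some $f\in\Lambda$, and the $\fc_N$ stabilize modulo each power of $\fm$. Their limit is a {\it non-zero} ideal $\fc$ with $f\fc\subset\fs\fc$. As $\Lambda$ is a domain, the determinant trick shows that a power of $f$ lies in $\fs$. So $x_1(f)=0$.

On the other hand, $x_1(f)$ is the product of $t(\rho_1)$ and of the discriminants of the $\rho_1(\sigma_j)$. None of these factors is zero. This is a contradiction.
\end{proof}

\section{Representations unramified outside 2.}\label{s4}

In this paragraph we show that the assumption of pro-$2$ image in theorem~\ref{lift} always holds. The method is that of Tate \cite{Ta}.

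\begin{prop}\label{tate}
A continuous homomorphism $G_\Q\to\Sp_4(\overline\F_2)$ which is unramified outside $2$ has a $2$-group as its image.
\end{prop}
\begin{proof}
Let $L$ be the compositum of its splitting field with $\Q(\zeta_{16})$. Let $a$ and $b$ be the short and the long simple root of $\Sp_4$. In characteristic two, the root subgroups of $a+b$ and $2a+b$ are central in the maximal unipotent subgroup, and they contain all squares. So the wild inertia group of $L$ at $2$ has exponent dividing $4$, and its squares are central.

Let $K$ be the maximal tame subfield of a completion of $L$, and let $e$ be its ramification index. By \cite[Corollary 2.18]{MS}, the completion lies in a compositum of extensions of $K$ with group $\Z/2$, $\Z/4$ or dihedral of order $8$. Each of these is the Galois closure of a tower of at most two quadratic extensions.

A ramified quadratic extension $K'/K$ has break $s\le2e$. A quadratic extension of $K'$ has break at most $4e$. In the upper numbering of $K$ this becomes at most $s+(4e-s)/2\le3e$. If $K'/K$ is unramified, the bound is $2e$. So the upper breaks over $\Q_2$ are at most $3$, and the different has valuation less than $4$. The root discriminant of $L$ is therefore less than $16$.

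A totally imaginary field of degree $n$ and discriminant $d$ satisfies
\[
\tfrac1n\log|d|\ge3.108-6.861\,n^{-2/3}
\]
(\cf\cite{Po}). Since $\log16<2.773$, we get $[L:\Q]\le92$. So $H=\Gal(L/\Q(\zeta_{16}))$ has order at most $11$.

The field $\Q(\zeta_{16})$ has class number one, and it has a single prime above $2$, with residue field $\F_2$. So it has no non-trivial abelian extension of odd degree unramified outside $2$. This excludes the orders $3,5,7,9$ and $11$.

If $H$ has order $6$ or $10$, its subgroup $C$ of odd order is normal in $\Gal(L/\Q)$. Dividing by the $2$-part of the centralizer of $C$, we get a $C$-extension of a cyclic field whose degree divides $4$. That field lies in $\Q(\zeta_{16})$, which gives the same contradiction. So $H$ is a $2$-group.
\end{proof}

\begin{cor}\label{base}
An admissible system which is unramified outside $2$, and has finite inertia at $2$, is automorphic.
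\end{cor}
\begin{proof}
By proposition~\ref{adm}, a $2$-adic member is strongly irreducible and potentially crystalline. After enlarging $E$ it has a self-dual lattice, as in lemma~\ref{start}. By proposition~\ref{tate} its image is pro-$2$, and theorem~\ref{lift} applies.
\end{proof}

\section{Lowering the monodromy at a bad prime.}\label{s5}

In this paragraph $\cR$ is an admissible system, and $N_q$ is its monodromy operator at a prime $q$. We assume the following condition.
\begin{equation}\label{star}
\parbox{0.82\textwidth}{If inertia at $q$ is unipotent and $N_q$ has rank one, then the four eigenvalues of Frobenius at $q$ are distinct.}
\end{equation}
We fix a prime $p$ at which inertia is unipotent and $N=N_p\ne0$. Let $\rho$ be a $p$-adic member of $\cR$, and put $D=D_{st}(\rho|_{G_{\Q_p}})$.

\begin{lem}\label{flag}
For $I=\{2\}$ or for $I=\{1,3\}$, there is a self-dual flag of $(\varphi,N)$-stable subspaces $D_i\subset D$, of dimension $i\in I$, with two properties.
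\begin{enumerate}
\item $D_i\cap\Fil^{k_{i+1}}D=0$.
\item $a_i=\det(\varphi|D_i)$ is a simple eigenvalue of $\varphi$ on $\wedge^iD$.
\end{enumerate}
If $N$ has rank one, we can take $I=\{2\}$.
\end{lem}
\begin{proof}
By purity, the eigenvalues of $\varphi$ are as in the following table.
\[
\begin{array}{|c|c|c|c|}
\hline
\text{rank of }N&\text{eigenvalues}&\text{relations}&\text{complex absolute values}\\ \hline\hline
1&\alpha,\ a,\ pa,\ \beta&a=\pm p,\ \alpha\beta=p^3&p^{3/2},\ p,\ p^2,\ p^{3/2}\\ \hline
2&a,\ b,\ pa,\ pb&ab=\pm p^2&p,\ p,\ p^2,\ p^2\\ \hline
3&a,\ pa,\ p^2a,\ p^3a&a=\pm1&1,\ p,\ p^2,\ p^3\\ \hline
\end{array}
\]
The plane $\mathsf L=\Fil^{k_3}D$ is Lagrangian, and it lies in the hyperplane $\mathsf H=\Fil^{k_2}D$. Note that $k_3\ge2$. So, by weak admissibility, a stable line of slope at most $1$ is not in $\mathsf L$.

The weights induced on a Lagrangian include one from each pair $\{k_i,k_{5-i}\}$. If they include $k_4$, their sum exceeds $3$. So a stable Lagrangian of total slope at most $2$ is either transversal to $\mathsf L$, or has weights $\{k_1,k_3\}$. In the second case it meets $\mathsf H$ in a line, and this line lies in $\mathsf L$.

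{\it Rank one.} Let $e_\alpha,e_a,e_\beta$ be eigenvectors. The vector $e_a$ spans the image of $N$, and $e_a\notin\mathsf L$. If $\mathsf L$ met both $\langle e_\alpha,e_a\rangle$ and $\langle e_\beta,e_a\rangle$, it would contain vectors $e_\alpha+xe_a$ and $e_\beta+x'e_a$. But these are not orthogonal. So one of the two planes serves as $D_2$. Property (2) follows from the table and \eqref{star}.

{\it Rank two.} If the Lagrangian $\ker N$ is transversal to $\mathsf L$, we take it as $D_2$. Otherwise the line $\ker N\cap\mathsf H$ lies in $\mathsf L$. On $\ker N$, the operator $\varphi/p$ preserves the symmetric form $\langle x,N^{-1}y\rangle$, so it is semisimple. If $a=b$, our line would be stable of slope $1$, which is impossible. So $a\ne b$, and one of the two eigenlines is not in $\mathsf H$. We take it as $D_1$, and put $D_3=D_1^\perp$.

{\it Rank three.} If $\ker N^2$ is transversal to $\mathsf L$, we take it as $D_2$. Otherwise $\ker N^2\cap\mathsf H$ lies in $\mathsf L$. Then $D_1=\ker N$, which has slope $0$, is not in $\mathsf H$. Again we put $D_3=D_1^\perp$.
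\end{proof}

Rank one $(\varphi,\Gamma)$-modules $\mathsf R(\eta)$ over $\Q_p$ correspond to characters $\eta$ of $\Q_p^\times$. We write $\eta=[k,a]$ for the crystalline one of weight $k$ and Frobenius eigenvalue $a$. Thus $\eta(p)=ap^{-k}$, and
\[
\Hom(\mathsf R(\eta),D_{rig}(V))=\Fil^kD_{cris}(V)^{\varphi=a}.
\]
A non-zero map $\mathsf R(\eta)\to D_{rig}(V)$ will be called an {\it $\eta$-period} of $V$.

In a family, the cohomology of a $(\varphi,\Gamma)$-module is computed by a perfect complex in non-negative degrees, compatible with base change \cite[\S4.4]{KPX}. This has two consequences. First, the existence of an $\eta$-period is a closed condition. Second, suppose that periods exist at all points of a reduced base, and that at one point the period is unique up to scalars. Then it lifts to every infinitesimal neighborhood of that point, since the first differential of a minimal complex vanishes.

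We now recall the parabolic eigenvarieties (\cf\cite[\S3]{Lo}, \cite{HL}, and \cite[\S2]{NT2} for the Galois side). Let $\Sigma$ contain $2$ and the bad primes of $\cR$. Let $F$ be a field as in (B) in which $\Sigma$ splits completely. We take the tame level that bounds the conductor by that of $\rho$, and the parabolic subgroup of $\GL_4$ whose blocks are separated at $I$.

The weight space $\cW$ parametrizes one character of $\Z_p^\times$ for each block and each place of $F^+$ above $p$. An algebraic weight shifts the $k_j$ by an integer which is constant on each block. A point $z$ of the eigenvariety $\cE_F$ consists of a weight, a semisimple conjugate self-dual representation $\rho_z$ of $G_F$, and characters $\eta_{v,i}$ for $v|p$ and $i\in I$. We use it only where $\rho_z$ is irreducible, so that the $\rho_z$ locally form a family.

\begin{enumerate}
\item[(E1)] $\cE_F$ is a reduced closed subspace of the rigid space of all such data. It is equidimensional, of dimension $\dim\cW$.
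\item[(E2)] Take an automorphic representation of the given tame level and of algebraic weight, semistable at $p$, with a $(\varphi,N)$-stable flag $(D_i)_{i\in I}$ at each $v|p$. It defines a point, at which $\eta_{v,i}=[\text{sum of the $i$ lowest weights},\ \det(\varphi|D_i)]$. Such points are called {\it classical}.
\item[(E3)] In an affinoid, a point of algebraic weight is classical if the gaps between the blocks are large enough. These points are Zariski dense in suitable small neighborhoods of any point of algebraic weight.
\end{enumerate}

It follows that $\wedge^i\rho_z|_{G_v}$ has an $\eta_{v,i}$-period near any point of algebraic weight. The same holds on the eigenvariety of the Borel subgroup.

The representation $\rho|_{G_F}$ and the characters $\eta_{v,i}=[k_1+\dots+k_i,a_i]$ give a point $x_F$ of the ambient space.

\begin{lem}\label{class}
If $x_F\in\cE_F$, then $\rho|_{G_F}$ is automorphic.
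\end{lem}
\begin{proof}
The point is represented by an eigenvector in the Jacquet module, for the Borel subgroup, of the locally analytic automorphic forms on $G$. This vector has the dominant weight $\lambda$ that corresponds to $k_1,\dots,k_4$. It is killed by $\theta_\alpha=X_{-\alpha}^{\lambda(\alpha^\vee)+1}$ for the simple roots $\alpha$ of the Levi subgroup. If it is also killed by the remaining $\theta_\alpha$, then it is locally algebraic, and we are done by (B).

Otherwise, let $\alpha$ be a root for which it is not killed, at the place $v$ and the position $i\in I$. The image under $\theta_\alpha$ is again an eigenvector \cite[\S4.4]{Em}. It has the same Galois representation and the same smooth character, while $k_i$ and $k_{i+1}$ are exchanged. So $\wedge^i\rho|_{G_v}$ has a period of type $[k_1+\dots+k_{i-1}+k_{i+1},a_i]$. By lemma~\ref{flag}(2) this period spans $\wedge^iD_i$. But by lemma~\ref{flag}(1) the filtration of $\wedge^iD_i$ jumps at $k_1+\dots+k_i$. This is a contradiction.
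\end{proof}

\begin{lem}\label{etale}
If $\rho|_{G_F}$ is automorphic, then $\cE_F\to\cW$ is a local isomorphism at $x_F$.
\end{lem}
\begin{proof}
The point $x_F$ is classical. By (E1) it suffices to show that a tangent vector with constant weight is zero. Such a vector gives a first order deformation $\tilde\rho$ of $\rho|_{G_F}$. We claim that $\tilde\rho$ is de Rham at each $v|p$.

By Fontaine's theory of almost de Rham representations \cite[\S3]{Fo}, the obstruction is an endomorphism $\nu$ of $D$. It preserves the Hodge filtration. It is zero on the graded pieces, because the Sen weights are constant.

By lemma~\ref{flag}(2), the period that spans $\wedge^iD_i$ lifts to a crystalline period of $\wedge^i\tilde\rho$. So $\nu$ kills $\wedge^iD_i$, and hence preserves $D_i$. By lemma~\ref{flag}(1), the flag splits the Hodge filtration at the positions in $I$. Therefore $\nu$ is block diagonal.

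Consider a block with weights $k_j,k_{j+1}$. Twist the family over $\cE_F$ by the weight character of this block, so that these two weights become constant. Take the connection on
\[
t^{k_j}D^+_{dif}\big/t^{k_{j+1}+1}D^+_{dif}.
\]
Near $x_F$, its generalized kernel is a direct summand of rank two. The connection vanishes on this summand at the classical points, which are de Rham. So it vanishes identically. On our tangent vector, it is the map induced by $\nu$ on $\Fil^{k_j}/\Fil^{k_{j+1}+1}$. Thus $\nu=0$, as claimed.

By purity, $H^1_g=H^1_f$ for $\ad\rho$ at all finite places. So $\tilde\rho$ is trivial by (C). Since $a_i$ is a simple eigenvalue, the lifted period then forces $\eta_{v,i}$ to be constant.
\end{proof}

\begin{prop}\label{lower}
There is a sequence of admissible systems $\cR_y$ satisfying \eqref{star}, with the following properties.
\begin{enumerate}
\item At each prime $q\ne p$, inertia acts on $\cR_y$ as it does on $\cR$.
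\item At $p$, inertia acts unipotently on $\cR_y$, and the monodromy has smaller rank than $N_p$.
\item If all the $\cR_y$ are automorphic, then so is $\cR$.
\end{enumerate}
\end{prop}
\begin{proof}
By proposition~\ref{adm} and (A), $\rho$ is automorphic over a field $F\supset F_\Sigma$ as above which is Galois over $\Q$. The group $\Gal(F/\Q)$ permutes the classical points. It fixes $x_F$, because the flag of lemma~\ref{flag} is self-dual and defined over $\Q_p$. So it acts on the germ of $\cE_F$ at $x_F$.

Its fixed locus in $\cW$ is a curve near the origin. The algebraic points of this curve shift the first block by $-n$ and the last one by $n$. By lemma~\ref{etale}, a small disc $U$ in the curve lifts to a family of fixed points of $\cE_F$. We obtain a family $\rho_U$ of representations of $G_F$, with Galois invariant trace. We shrink $U$ freely.

The determinant of $\rho_U$ is invariant and conjugate self-dual, so it is constant. For $g\in G_\Q$ there is an intertwiner between $\rho_U$ and its conjugate by $g$, unique up to a unit. We normalize it so that it specializes to $\rho(g)$ and has determinant $\det\rho(g)$. This requires only the fourth roots of finitely many functions close to $1$.

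By uniqueness, these intertwiners extend $\rho_U$ to $G_\Q$. The extension is self-dual up to a twist. The sign and the multiplier of the duality are locally constant. So $\rho_U$ is symplectic, with multiplier $\ve^{-3}$.

Let $y$ run through the algebraic points of $U$ with $n$ large. They accumulate at the center, and they are classical by (E3). An irreducible regular representation which is not strongly irreducible is induced from a field of degree at most $4$. The ramification being bounded, only finitely many such fields can occur. So we may assume that all the $\rho_y$ are strongly irreducible. By proposition~\ref{adm} they belong to admissible systems $\cR_y$.

At $q\ne p$, purity implies that the restriction to inertia is constant near $\rho$ \cite[Lemmas 1.3.2 and 1.3.4]{BLGGT}. The distinctness of the Frobenius eigenvalues is an open condition. This gives (1), and \eqref{star} away from $p$.

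The valuations of the $\eta_i(p)$ are constant on $U$, and the Newton polygon lies above the Hodge polygon. So the slopes of $\varphi$ at $y$ are $-n+O(1)$ on the first block and $n+O(1)$ on the last. On the middle block, if there is one, they are bounded. For $n$ large, the monodromy $N_y$ therefore preserves the blocks.

If $I=\{1,3\}$, then $N_y$ has rank at most $1$, whereas $N_p$ has rank at least $2$. Condition \eqref{star} holds at $p$ in view of the slopes.

If $I=\{2\}$, the two blocks are dual, so $N_y$ has rank $0$ or $2$. This suffices when $N_p$ has rank $3$. Suppose that $N_p$ has rank $1$ or $2$, and that $N_y\ne0$ for a sequence of points $y$ tending to the center. On the first block the eigenvalues are then $a_y$ and $pa_y$, and $\rho_y$ has a period of type $[k_1-n,a_y]$. As $\eta_2$ converges, these characters converge along a subsequence to a character $[k_1,a']$ with $pa'^2=a_2$.

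The existence of a period is a closed condition, so $a'$ is an eigenvalue of $\varphi$ on $D$. Its complex absolute value is $p^{3/4}$ in rank $1$, and $p^{1/2}$ in rank $2$. Neither value occurs in the table. This proves (2).

Finally, suppose that the $\cR_y$ are automorphic. Restrict $\rho_U$ to $F_\Sigma$, and keep the characters $\eta_i$. This gives an analytic map from $U$ to the ambient space of $\cE_{F_\Sigma}$. By (E2) it sends the Zariski dense set of points $y$ into $\cE_{F_\Sigma}$. Hence $x_{F_\Sigma}\in\cE_{F_\Sigma}$. By lemma~\ref{class}, $\rho$ is automorphic over $F_\Sigma$. This field is abelian, so $\rho$ is automorphic over $\Q$ by (A).
\end{proof}

\section{Automorphy and the $L$-function.}\label{s6}

We can now put the previous paragraphs together.

\begin{thm}\label{main}
Let $\cR$ be an admissible compatible system satisfying \eqref{star}. Assume that inertia acts unipotently at every odd prime, and that at $2$ it acts either unipotently or through a finite group. Then $\cR$ is attached to a cuspidal automorphic representation of $\GL_4$ over $\Q$.
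\end{thm}
\begin{proof}
We argue by induction on the sum of the ranks of the $N_p$. If this sum is zero, the statement is corollary~\ref{base}. Otherwise, apply proposition~\ref{lower} at a prime with $N_p\ne0$. The systems $\cR_y$ satisfy the same hypotheses, with a smaller sum. So they are automorphic, and therefore $\cR$ is.
\end{proof}

\begin{thm}\label{CY}
Let $X$ be a smooth projective geometrically connected threefold over $\Q$, with $h^{3,0}=h^{2,1}=1$. Assume that for each prime $p$ there is an $\ell\ne p$ such that inertia at $p$ acts unipotently on $H^3(X_{\overline\Q},\Q_\ell)$. Then one of the following holds.
\begin{enumerate}
\item $H^3$ is absolutely irreducible, and there is a cuspidal automorphic representation $\Pi$ of $\GL_4$ over $\Q$ with
\[
L(H^3,s)=L(\Pi,s-\tfrac32).
\]
\item $H^3$ is reducible over $\overline\Q_\ell$, and its semisimplification has $L$-function $L(f,s)L(g,s-1)$, for newforms $f$ and $g$ of weights $4$ and $2$.
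\end{enumerate}
In both cases the completed $L$-function is entire, and it satisfies the expected functional equation relating $s$ and $4-s$.
\end{thm}
\begin{proof}
The semisimplifications of the $H^3(X_{\overline\Q},\overline\Q_\ell)$ form a compatible system $\cR$. It is pure of weight $3$, with Hodge--Tate weights $0,1,2,3$. By Poincar\'e duality it is symplectic with multiplier $\ve^{-3}$. If a member is reducible, lemma~\ref{red} gives case (2).

Suppose that all members are irreducible. The number field cut out by the group of components of the Zariski closure does not depend on $\ell$. It is unramified at every prime, because inertia acts unipotently. So it is $\Q$, and $\cR$ is admissible.

It remains to check \eqref{star}. If it failed at $p$, we would have $\alpha=\beta=\pm p^{3/2}$ in the table of lemma~\ref{flag}. The trace of Frobenius would then be $\pm(p+p^2)\pm2p^{3/2}$. By proposition~\ref{adm}(3), this number lies in $\Q_\ell$ for every $\ell\ne p$. That is impossible. Theorem~\ref{main} now gives case (1).

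The equality of the bad Euler factors is local-global compatibility. The analytic statements are those of Godement and Jacquet.
\end{proof}

\begin{rem}
In case (1) the representation $\Pi$ is self-dual. It is of symplectic type, since its archimedean parameter is not orthogonal. By Arthur's classification for $\GSp_4$ (\cf\cite{GT}) and by \cite{Sch}, it comes from a paramodular Siegel newform of genus two and weight three, whose level is the conductor of $H^3$. This is the form of modularity envisaged in \cite{CS}. The translation is subject to the same provisos as Arthur's work. Theorems~\ref{main} and \ref{CY} do not use it.
\end{rem}

\end{document}
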